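# Flexibility and the algebraic density property: a counterexample and a criterion

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge4$ we construct a smooth flexible affine variety, with an algebraic volume form, that has neither the algebraic density property nor the algebraic volume density property. This answers a question of Arzhantsev, Flenner, Kaliman, Kutzschebauch and Zaidenberg. The obstruction is a subalgebra of the coordinate ring preserved by all complete algebraic vector fields. We prove that on a flexible variety this is the only obstruction to the algebraic density property. We deduce that the property holds for all smooth flexible surfaces, for all smooth flexible $\mathrm{SL}_2$-varieties, and for cyclic quiver varieties with generic parameter.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be a smooth irreducible affine variety and $\operatorname{Vec}(X)$ its Lie algebra of algebraic vector fields. Vector fields are algebraic unless stated otherwise. A field is *complete* if its flow, which need not be algebraic, exists for all complex times.

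- $X$ has the *algebraic density property* (ADP) if the complete fields generate $\operatorname{Vec}(X)$ as a Lie algebra.
- Given an algebraic volume form $\omega$, $X$ has the *algebraic volume density property* (AVDP) if the complete $\omega$-preserving fields generate the Lie algebra of all $\omega$-preserving fields.
- $X$ is *flexible* if the locally nilpotent derivations (LNDs) span every tangent space.

An *overshear* is a field $sD$ with $D$ an LND and $D^2s=0$. Overshears are complete. If they generate $\operatorname{Vec}(X)$, then $X$ has the *algebraic overshear density property* [AK].

The density properties are the basis of Andersén–Lempert theory, and flexibility is their counterpart in affine algebraic geometry. The missing implication in the standard comparison [Ku] is whether flexibility gives the density properties in dimension at least two. The volume version was posed in [AFKKZ] (see also [KL]):

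> Does a flexible affine algebraic manifold equipped with an algebraic volume form have the algebraic volume density property?

**Previous results.** A flexible variety has the ADP if it carries a compatible pair of complete fields (Kaliman–Kutzschebauch [KK1]) or a compatible tuple [AFHKS]. The ADP is known for affine homogeneous spaces other than $\mathbb C$ and tori [KK3], for vector bundles over flexible varieties [AK], and for $X\times\mathbb C$ and $X\times\mathbb C^*$ with $X$ flexible [HKR].

Andrist, Draisma, Freudenburg, Huang and Kutzschebauch [ADFHK] proved the ADP for flexible $\mathrm{SL}_2$-varieties whose coordinate ring contains a highest weight vector of weight 1 or 2. This covers cyclic quiver varieties with $m\le2$ vertices in the cycle, and they asked about $m\ge3$.

Among flexible surfaces, the ADP is known for Danielewski surfaces [KK2] and Danilov–Gizatullin surfaces [Do1]. The holomorphic density property is known for Gizatullin surfaces with reduced degenerate fibre [An], but not for all flexible surfaces (see [AK]).

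**New results.** The answer to the general question is no.

**Theorem A.** *For every $n\ge4$ there is a smooth flexible affine variety $X$ of dimension $n$, with an algebraic volume form $\omega$, that has neither the ADP nor the AVDP. More precisely, some subalgebra $B_+\subset\mathbb C[X]$ is preserved by every complete field, but not by every field $V$ for which $\iota_V\omega$ is exact.*

Such a subalgebra is the only obstruction to the ADP, and it is often easy to exclude.

**Theorem B.** *Let $X$ be a smooth flexible affine variety of dimension at least 2.*

1. *$X$ has the ADP if and only if $\mathbb C$ and $\mathbb C[X]$ are the only unital subalgebras of $\mathbb C[X]$ preserved by all complete fields.*
2. *Suppose there is a finite morphism $(b_1,\dots,b_r):X\to\mathbb C^r$ such that each $b_i$ is annihilated by some nonzero complete field $V_i$. Then $X$ has the ADP. If the $V_i$ are LNDs, then $X$ has the algebraic overshear density property.*

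No compatibility among the $V_i$ is required.

**Corollary C.** *The following have the algebraic overshear density property:*

1. *every smooth flexible affine surface;*
2. *every smooth flexible affine variety with a nontrivial $\mathrm{SL}_2$-action;*
3. *every positive-dimensional cyclic quiver variety whose parameter is generic in the sense of [CEET], for every $m$.*

*Every smooth flexible affine variety with an effective action of $(\mathbb C^*)^2$ has the ADP.*

We do not decide whether all flexible threefolds have the ADP, or whether the varieties of Theorem A have the holomorphic density property.

Section 2 proves Theorem B and Corollary C. Sections 3–6, which are independent of it, prove Theorem A. There we extend Makar-Limanov's degeneration method [ML] from LNDs to arbitrary complete fields. The examples are affine $\mathbb G_a$-bundles over complements of codimension two subsets, in the spirit of [DF]. We also use the period function of a holomorphic flow, an idea going back to Suzuki [Su].

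## 2. The criterion

In this section $X$ is smooth, affine and flexible of dimension $n\ge2$. Put $B=\mathbb C[X]$ and $K=\operatorname{Frac}B$. For a field $v$ and a 1-form $\alpha$, let $v\otimes\alpha$ denote the endomorphism $V\mapsto\alpha(V)v$.

The starting point is a second-order relative of the bracket identity in [KK1]. Its right-hand side is $B$-linear in $V$.

**Lemma 2.1.** *Let $D,V$ be vector fields and $a,s$ functions, with $Da=0$. Then*
$$[sD,[aD,V]]-[asD,[D,V]]=V(a)\,D(s)\,D .$$

*Proof.* Put $V'=[D,V]$. Then $V'(a)=D(Va)$ and $[aD,V]=aV'-V(a)D$. Hence
$$[sD,[aD,V]]=a[sD,V']-sD(Va)\,D+V(a)D(s)D,$$
$$[asD,V']=a[sD,V']-sD(Va)\,D .$$
Subtract. ∎

**Proposition 2.2.** *Let $L\subset\operatorname{Vec}(X)$ be a Lie subalgebra containing all overshears. Then $M=\{b\in B: bL\subset L\}$ is an $L$-stable subalgebra of $B$ with $\operatorname{Frac}M=K$.*

*Proof.* Clearly $M$ is a subalgebra. It is $L$-stable because $V(b)V'=[V,bV']-b[V,V']$.

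Let $\mathcal E$ be the $\mathbb C$-algebra of $B$-linear endomorphisms of $\operatorname{Vec}(X)$ that preserve $L$. For a nonzero LND $D$, choose a local slice $s$, so that $Ds\ne0=D^2s$, and put $\hat D=D(s)D$. Lemma 2.1, applied with $bs$ in place of $s$, gives
$$b\,\hat D\otimes da\in\mathcal E\qquad\text{for all }a,b\in\ker D. \tag{2.1}$$

Choose LNDs $D_1,\dots,D_n$ forming a basis of $K\otimes_B\operatorname{Vec}(X)$. Since $\ker D_i$ has transcendence degree $n-1$, the forms $da$ with $a\in\ker D_i$ span the annihilator of $D_i$ over $K$. So the $K$-algebra $K\mathcal E$ contains all off-diagonal matrix units for this basis. As $n\ge 2$, it is the full matrix algebra.

Fix a nonzero $T=v\otimes\alpha\in\mathcal E$ of the form (2.1), and put
$$C=\{\alpha(Sv):S\in\mathcal E\}\subset B.$$
We have $TST=\alpha(Sv)T$. Therefore the vector space $C$ is closed under multiplication, and $C\cdot\mathcal ET\mathcal E\subset\mathcal E$.

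Choose $S_i,S_j'\in\mathcal E$ such that the $v_i=S_iv$ form a $K$-basis of the fields and the $\alpha_j=\alpha\circ S_j'$ form a $K$-basis of the 1-forms. The matrix $G_{ji}=\alpha_j(v_i)$ has entries in $C$. So does its adjugate, because $n\ge2$. Moreover
$$\det G\cdot\mathrm{Id}=\sum_{i,j}\operatorname{adj}(G)_{ij}\,S_iTS_j' .$$
Thus $\det G\cdot C\subset M$, with $\det G\neq0$.

Now let $D$ be any nonzero LND, and take a nonzero $T'=\hat D\otimes da$ as in (2.1). Choose $S,S'\in\mathcal E$ with $c=\alpha(ST'S'v)\ne0$. By (2.1), $c\ker D\subset C$. Hence $\ker D\subset\operatorname{Frac}M$.

It remains to see that the algebra $B_0$ generated by the kernels of the nonzero LNDs has fraction field $K$ (cf. [Do2]). It is stable under the automorphisms $\exp(tD_1)$, hence under $D_1$. Since $D_1$ is nonzero on $\ker D_2$, the algebra $B_0$ contains a local slice of $D_1$. A local slice and $\ker D_1$ together generate $K$. ∎

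**Lemma 2.3.** *Suppose $L\subset \operatorname{Vec}(X)$ spans every tangent space. If an $L$-stable subalgebra $M\subset B$ contains a nonzero ideal of $B$, then $M=B$.*

*Proof.* The nonzero ideal $J=\{b:bB\subset M\}$ is $L$-stable, because $V(b)c=V(bc)-bV(c)$. Suppose $J$ vanishes at a point. Take an element of $J$ with the least order of vanishing there. Some field in $L$ lowers this order, a contradiction. So $J=B$. ∎

**Proof of Theorem B.** Let $L$ be the Lie algebra generated by the complete fields. For the last assertion of (2), let it instead be generated by the overshears. Let $M$ be as in Proposition 2.2. If $M=B$, then $L$ is a $B$-submodule spanning every tangent space, so $L=\operatorname{Vec}(X)$.

(1) If there is no intermediate stable subalgebra, then $M=B$ by Proposition 2.2. Conversely, assume the ADP. A stable subalgebra with a nonconstant element $b$ contains the nonzero ideal $\{V(b):V\in\operatorname{Vec}(X)\}$. It equals $B$ by Lemma 2.3.

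(2) We have $\mathbb C[b_i]V_i\subset L$. Since $\operatorname{Frac}M=K$, there is $m_i\in M$ with $V_i(m_i)\ne0$. Stability of $M$ gives $V_i(m_i)\,\mathbb C[b_i]\subset M$.

Let $P$ be the algebra generated by the $b_i$ and by finitely many elements of $M$ that generate the field $K$. Then $cP\subset M$ for $c=\prod_iV_i(m_i)\neq0$. As $B$ is finite and birational over $P$, the conductor is a nonzero ideal of $B$ contained in $P$. So $M$ contains a nonzero ideal, and $M=B$ by Lemma 2.3. ∎

**Proof of Corollary C.** We verify the hypothesis of Theorem B(2).

*Surfaces.* Take generically independent LNDs $D_1,D_2$ and nonconstant functions $f\in\ker D_1$, $g\in\ker D_2$. Take a smooth projective completion of $X$ on which $f$ and $g$ are morphisms to $\mathbb P^1$. Its boundary is a connected curve, because $X$ is affine.

Suppose $f$ is nonconstant on a boundary component $E$. A general point of $E$ is then the point at infinity of a general $D_1$-orbit, on which $g$ is a nonconstant polynomial. So $g\equiv\infty$ on $E$. The same holds with $f$ and $g$ interchanged.

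Consequently, if $f$ and $g$ are both finite at some point of a boundary component, both are constant on that component. By connectedness they would be finite on the whole boundary, hence constant. So $(f,g):X\to\mathbb C^2$ is proper, and therefore finite.

*Group actions* (cf. Popov [Po]). A simple $\mathrm{SL}_2$-module is spanned by the translates of a highest weight vector. Each translate is fixed by a unipotent subgroup. Thus $B$ is generated by finitely many functions, each killed by a nonzero LND. For $(\mathbb C^*)^2$, the algebra $B$ is generated by weight vectors, and each is fixed by a one-dimensional subtorus.

*Cyclic quiver varieties.* As in [ADFHK, §5.5], points are represented by quadruples $(P,Q,v,w)$ with $[P,Q]+vw=\Lambda$. Here $P,Q$ are block-cyclic matrices in opposite directions, $v$ is a column and $w$ is a row. By [CEET], as recalled there, the variety is smooth and the $\mathbb G_a$-actions
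$$Q\mapsto Q+tP^{jm-1},\qquad P\mapsto P+tQ^{jm-1}\qquad(j\ge1)$$
generate a transitive group. So the variety is flexible.

Each of the two families consists of Hamiltonian flows of Poisson-commuting functions, so neither is transitive alone. Hence both contain nontrivial actions. The first family fixes all $\operatorname{tr}P^j$ and the second fixes all $\operatorname{tr}Q^j$.

We claim that the coordinate ring is finite over the algebra generated by these traces. Pass to the associated graded ring for the degree filtration. It then suffices to show that all invariants of positive degree vanish whenever $[P,Q]+vw=0$ and $P,Q$ are nilpotent.

Matrices whose commutator has rank at most one are simultaneously triangularizable [EG, Lemma 12.7]. So every nonempty word in $P,Q$ is nilpotent. Also $wUv=-\operatorname{tr}(U[P,Q])=0$ for every word $U$. Thus the traces along all oriented cycles of the doubled quiver vanish, and these generate the invariants [LP]. ∎

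## 3. Two lemmas

**Lemma 3.1.** *Let $Z$ be an irreducible affine variety, $V$ a derivation of $\mathbb C[Z]$, and $\varepsilon\ne0$ a regular function with $V(\varepsilon)=0$. If $\{\varepsilon\ne0\}$ is smooth and $V$ is complete there, then $V$ is complete on $Z$.*

*Proof.* For $f\in\mathbb C[Z]$, the Taylor series of $f$ along the integral curve through $q$ is $\sum_j V^jf(q)\,T^j/j!$. On a compact subset of $\{\varepsilon\ne0\}$, Cauchy's estimates give $|V^jf|\le C_\rho\,j!\,\rho^{-j}$ for every $\rho>0$.

Every point $q\in Z$ is the centre of a holomorphic disc with boundary in $\{\varepsilon\ne0\}$. By the maximum principle the same estimates hold at $q$. So the series is entire. ∎

Call a nonzero polynomial $P(y,t)$ over an algebraically closed field **simple** if, for each irreducible factor of $P$, the leading coefficient with respect to $t$ has at most one root, not counting multiplicity. Write $\chi$ for the topological Euler characteristic.

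**Lemma 3.2.** *Let $0\ne P\in\mathbb C[y,t]$ and suppose $\chi(\{P=0\})=1$. Then either $P$ is simple, or $P=c(y)P_1^{\,j}$ with $\deg_tP_1=1$.*

*Proof.* Let $C_i=\{P_i=0\}$ be the irreducible components. If $\deg_tP_i\ge1$, then every root of the leading coefficient of $P_i$ is the value of $y$ at a place at infinity of $C_i$. Also $y$ has a pole at some such place. So $P$ is simple if every $C_i$ has at most two places at infinity.

Assume that some component has at least three places at infinity, and hence $\chi\le-1$. We always have $\chi(C_i)\le1$, and equality forces the normalization to be $\mathbb C$. For a connected component $C'$ of $\{P=0\}$, adding irreducible components one at a time gives
$$1-\chi(C')\ge\sum_{C_i\subset C'}\bigl(1-\chi(C_i)\bigr). \tag{3.1}$$
Thus every connected component has $\chi\le1$, and one has $\chi\le-1$. So the number $\nu$ of connected components with $\chi=1$ is at least 2. Their irreducible components have normalization $\mathbb C$.

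Let $f,f'$ be equations of two such irreducible components that are disjoint. Each is nowhere zero, hence constant, on the other curve. So $f'\mid f-c$ and $f\mid f'-c'$ for some constants, and $f'$ is proportional to $f-c$. It follows that the $\nu$ connected components are fibres $f=c_1,\dots,f=c_\nu$ of one polynomial $f$.

Let $\delta_i$ be the degree of $f|_{C_i}$, with $\delta_i=0$ if $f$ is constant on $C_i$. If $\delta_i>0$, then $f$ maps $C_i$ to $\mathbb C\setminus\{c_1,\dots,c_\nu\}$, so $\chi(C_i)\le\delta_i(1-\nu)$. The connected components other than the $\nu$ fibres have $\chi\le0$. Combining this with (3.1) gives
$$1\le\nu+(1-\nu)\sum_i\delta_i ,$$
so $\sum_i\delta_i\le1$.

If $f\in\mathbb C[y]$, then $f$ is linear and $\delta_i=\deg_tP_i$. This gives the second alternative.

Otherwise the leading coefficient of $f$ in $t$ is constant, because $\{f=0\}$ has only one place at infinity. Then $f$ has a pole at every place at infinity of $C_i$ where $y$ is finite. There are at most $\delta_i\le1$ such places, so $P$ is simple. ∎

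## 4. An auxiliary graded variety

### Construction

Let $(A(\xi)\mid\beta(\xi))$ be a general $4\times6$ matrix of linear forms in $\xi\in\mathbb C^3$, where $\beta$ is the last column. It has the following properties.

- **(G1)** $(A(\xi)\mid\beta(\xi))$ has rank 4 for all $\xi\ne0$.
- **(G2)** For every $p\in\mathbb C^5$, the linear map $\xi\mapsto A(\xi)p-\beta(\xi)$ has rank at least 2.
- **(G3)** The maximal minors of $A$ define ten reduced points $(1:m_i:m_i')$ of $\mathbb P^2$, with the $m_i$ distinct and $m_im_i'\ne0$.

Indeed, rank $\le3$ has codimension 3 among $4\times6$ matrices. Rank $\le1$ has codimension 6 among $4\times3$ matrices. Rank $\le3$ has codimension 2 and degree 10 among $4\times5$ matrices. Apply Bertini's theorem and a general linear change of $\xi$.

The variety
$$Y_0=\{(\xi,p)\in(\mathbb C^3\setminus0)\times\mathbb C^5:\ A(\xi)p=\beta(\xi)\}$$
is affine. By (G2), it is the complement of the zero section in the kernel line bundle over the closed subset of $\mathbb C^5$ where the rank in (G2) equals 2.

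Given $n\ge4$, put $k=n-2$, $x=(x_1,\dots,x_k)$, and
$$h=x_1\prod_{i=2}^kx_i(x_i-x_1),\qquad d=\deg h,\qquad e=2d+1 .$$
Grade $R=\mathbb C[x,w]$ by $\operatorname{wt}x_i=1$ and $\operatorname{wt}w=e$. Let $Y$ be the pullback of $Y_0\to\mathbb C^3$ under
$$\mathbb C^{k+1}\to\mathbb C^3,\qquad \xi=(x_1^{2e},x_2^{2e},w^2).$$
Then $Y$ is affine, and $S=\mathbb C[Y]$ is $\mathbb Z$-graded with $\operatorname{wt}p_j=0$. The functions $\xi_i$ have positive weight and generate the unit ideal of $S$. So $S$ has nonzero elements of negative weight.

Let $F_1,\dots,F_5\in R$ be the signed maximal minors of $A$. They have weight $8e$. Let $I$ be the ideal they generate and $W$ its zero set. Put
$$\Delta=\prod_{i=1}^{10}(x_2^{2e}-m_ix_1^{2e}),$$
a product of $20e$ distinct linear forms. The set $W$ has two components for each linear factor $\pi$ of $\Delta$, namely
$$\pi=0,\qquad w=\pm\gamma_\pi x_1^e,\qquad\text{where }\gamma_\pi\in\mathbb C^*. \tag{4.1}$$
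The ideal $I$ has height 2, so it is unmixed by the Hilbert–Burch theorem. It is generically reduced by (G3). Hence $I$ is radical.

By (G1), $Y$ is a principal $\mathbb G_a$-bundle over $\mathbb C^{k+1}\setminus W$. The action is generated by
$$\partial=\sum_jF_j\,\partial/\partial p_j,$$
which has weight $8e$. It follows that $Y$ is smooth, $\ker\partial=R$, and $S$ is a UFD with only constant units. Every nonzero linear form in $x$ is prime in $S$.

Write $\Delta=\sum_j r_jF_j$ with $r_j\in R$ of weight $12e$, and put $\tau=\sum_j r_jp_j$. Then
$$\partial\tau=\Delta,\qquad \operatorname{wt}\tau=12e,\qquad S[1/\Delta]=R[1/\Delta][\tau].$$
For $0\ne f\in S$, let $\deg f$ be its degree in $\tau$. If $\deg f=r$, put $\operatorname{lc}(f)=\partial^rf/r!\in R$. This is $\Delta^r$ times the leading coefficient of $f$ in $\tau$.

### Weight estimates

Let $\mathfrak p=(\pi,\eta)$, with $\eta=w\mp\gamma_\pi x_1^e$, be the ideal of a component (4.1). By (G1), $A$ has rank 3 modulo $\mathfrak p$. Its maximal minors generate $\mathfrak pR_{\mathfrak p}$. Row and column operations, and (G1) again, give
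$$S\otimes_RR_{\mathfrak p}=R_{\mathfrak p}[u,v]/(\pi v-\eta u-1),\qquad\partial=\text{unit}\cdot(\pi\partial_u+\eta\partial_v).$$

Let $T\supset R_{\mathfrak p}$ be a Noetherian local domain in which $\pi,\eta$ is a regular sequence. Then
$$\operatorname{lc}(f)\in(\pi,\eta)^{\deg f}\,T\qquad\text{for }0\neq f\in S\otimes_RT. \tag{4.2}$$
To see this, represent $f$ by a polynomial in $u,v$ of least total degree $r$. Its top form $f_r$ is not divisible by $\pi v-\eta u$. Since $\pi,\eta$ is a regular sequence, this means $f_r(\pi,\eta)\ne0$. So $\deg f=r$, and $\operatorname{lc}(f)$ is a unit times $f_r(\pi,\eta)$.

**Lemma 4.1.** *Let $0\ne f\in S$ be homogeneous.*

1. *If $\deg f\le1$, then $\operatorname{wt}f\ge0$.*
2. *If $f$ is simple as a polynomial in $(w,\tau)$ over $\overline{\mathbb C(x)}$, then $\operatorname{wt}f\ge12e\deg f$.*

*Proof.* (1) If $\deg f=0$, then $f\in R$. If $\deg f=1$, then $\partial f$ vanishes on $W$ by (4.2). So $\partial f\in I$, and $\partial f$ has weight at least $8e$.

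(2) Put $r=\deg f$. It suffices to show that $\pi^r\mid\operatorname{lc}(f)$ for every linear factor $\pi$ of $\Delta$, since then $\operatorname{wt}f+8er\ge20er$.

Choose a finite extension $F$ of $\mathbb C(x)$ over which $f$ splits into absolutely irreducible factors. Choose a discrete valuation ring $\mathcal O$ of $F$ dominating $\mathbb C[x]_{(\pi)}$, with uniformizer $\pi'$. Put $S'=S\otimes_{\mathbb C[x]}\mathcal O$.

The scheme $\operatorname{Spec}S'$ is a $\mathbb G_a$-bundle over the complement of two points of the special fibre of $\operatorname{Spec}\mathcal O[w]$. Hence $\pi'$ is prime in $S'$, and $S'[1/\pi']=F[w,\tau]$. We can therefore write
$$f=c\prod_if_i,\qquad c\in\mathcal O,\quad f_i\in S'\setminus\pi'S',$$
with each $f_i$ absolutely irreducible.

Since $f$ is simple, $\operatorname{lc}(f_i)=c_i\ell_i^{\,j_i}$, where $c_i\in\mathcal O$, $j_i\ge0$, and $\ell_i\in\mathcal O[w]$ is a primitive linear polynomial. The reduction of $\ell_i$ cannot vanish at both of the two points. Apply (4.2) to the local ring $T$ of $\mathcal O[w]$ at one of them where $\ell_i$ is a unit. We get $c_i\in(\pi,\eta)^{\deg f_i}T$.

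Reducing modulo $\eta$ gives $c_i\in\pi^{\deg f_i}\mathcal O$. Multiplying over $i$ gives $\operatorname{lc}(f)\in\pi^r\mathcal O[w]\cap R=\pi^rR$. ∎

## 5. Complete fields of negative weight

**Proposition 5.1.** *There is no nonzero complete vector field $V$ on $Y$ that is homogeneous of negative weight and satisfies $V(h)\in hS$.*

*Proof.* Suppose $V$ is such a field, of weight $-\mu<0$, with flow $\Phi$. Along a trajectory in $\{h\ne0\}$, the entire function $x_i/x_1$ omits $0$ and $1$ for $i\ge2$. It is constant by Picard's theorem. Also $V(x_1)\in x_1S$, because $x_1$ is a prime factor of $h$. So there is $\psi\in S$ of weight $-\mu$ with $V(x_i)=\psi x_i$ for all $i$.

In particular $Y^\circ=\{x_1\Delta\ne0\}$ is invariant. On it we use the coordinates
$$\lambda=x_1,\qquad s=(x_2/x_1,\dots,x_k/x_1),\qquad y=w/x_1^e,\qquad t=\tau/x_1^{12e}.$$
They identify $Y^\circ$ with $\mathbb C^*\times\Sigma\times\mathbb C^2$, where $\Sigma=\{\Delta(1,s)\ne0\}$.

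A homogeneous $f\in S$ has the form $\lambda^{\operatorname{wt}f}\tilde f(s;y,t)$. Call $s^0\in\Sigma$ *very general* if its coordinates are algebraically independent over a finitely generated field of definition of the polynomials under consideration. For such $s^0$, the polynomial $\tilde f(s^0;y,t)$ over $\mathbb C$ has the same factorization pattern as $f$ over $\overline{\mathbb C(x)}$. This includes the degrees of the factors and the numbers of roots of their leading coefficients.

Write
$$V=\lambda^{-\mu}\bigl(\varphi\,\lambda\partial_\lambda+a\,\partial_y+b\,\partial_t\bigr),\qquad\varphi,a,b\in\mathbb C[\Sigma][y,t].$$
Then $\psi=\lambda^{-\mu}\varphi$. The function $\alpha=V(w)-e\psi w=\lambda^{e-\mu}a$ lies in $S$ and has weight $e-\mu$. Put
$$r=\max(\deg_t\varphi,\ \deg_ta,\ \deg_tb-1).$$

**Step 1: $r\ge1$.** Suppose $r\le0$. Then $\psi,\alpha\in R$. Their weights force $\psi=0$ and $\alpha\in\mathbb C[x]$, of degree less than $e$.

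The flow of $V$ covers the translations $w\mapsto w+T\alpha(x)$, which must therefore preserve $W$. By (4.1), $\Delta$ divides $\alpha$, so $\alpha=0$. Thus $V=f\partial$, where $0\ne f\in S$ has degree at most 1 and weight $-\mu-8e$. This contradicts Lemma 4.1(1).

**Step 2: the top-order part of $V$.** Let subscripts denote coefficients of powers of $t$. On $Y^\circ\times\mathbb C$ consider the regular field
$$\lambda^{-\mu}\bigl(\varepsilon^r\varphi(s,y,t/\varepsilon)\,\lambda\partial_\lambda+\varepsilon^ra(s,y,t/\varepsilon)\,\partial_y+\varepsilon^{r+1}b(s,y,t/\varepsilon)\,\partial_t\bigr).$$
For $\varepsilon\ne0$ it is conjugate to $\varepsilon^rV$. By Lemma 3.1, its value at $\varepsilon=0$,
$$V^{\rm top}=\lambda^{-\mu}t^r\bigl(\varphi_r\,\lambda\partial_\lambda+a_r\,\partial_y+b_{r+1}\,t\partial_t\bigr),$$
is complete on $Y^\circ$.

Suppose $a_r\ne0$, and let $s^0$ be very general. On a general trajectory of $V^{\rm top}$ with $s=s^0$, the function $y$ is entire and nonconstant, and it omits the roots of $a_r(s^0,\cdot)$. By Picard's theorem there is at most one root. So $\alpha$ is simple of degree $r$. Lemma 4.1(2) gives $e-\mu\ge12e$, which is false.

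Hence $a_r=0$, and $s,y$ are constant along the trajectories of $V^{\rm top}$. Along them the entire function $g=\lambda^{-\mu}t^r$ satisfies $g'=(rb_{r+1}-\mu\varphi_r)g^2$. The equation $g'=cg^2$ has no nonzero entire solution when $c\ne0$. Therefore
$$a_r=0,\qquad rb_{r+1}=\mu\varphi_r\ne0. \tag{5.1}$$

**Step 3: an open set of periodic trajectories.** Put $\zeta=1/t$. We work holomorphically near a point $(s^*,y^*,\zeta=0)$ with $b_{r+1}(s^*,y^*)\ne0$. By (5.1),
$$V=\lambda^{-\mu}\zeta^{-r}\,\hat b\,\bigl(\hat\varphi\,\lambda\partial_\lambda+\zeta\hat a\,\partial_y-\zeta\partial_\zeta\bigr).$$
Here $\hat b,\hat\varphi,\hat a$ are holomorphic in $(s,y,\zeta)$, and on $\zeta=0$ we have $\hat b=b_{r+1}$ and $\hat\varphi=r/\mu$.

Let $\theta$ be the local first integral of $\hat a\partial_y-\partial_\zeta$ that equals $y$ on $\zeta=0$. In the coordinates $(s,\theta,\zeta)$, solve $\zeta\,\partial\rho/\partial\zeta=\hat\varphi-r/\mu$ with $\rho|_{\zeta=0}=0$. Put $\lambda_1=\lambda \exp\rho$. Then
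$$V=\lambda_1^{-\mu}\zeta^{-r}\,\kappa(s,\theta,\zeta)\Bigl(\frac r\mu\,\lambda_1\partial_{\lambda_1}-\zeta\partial_\zeta\Bigr),\qquad\kappa(s,\theta,0)=b_{r+1}(s,\theta).$$
Choose a polydisc in $(s,\theta,\zeta)$ on which $\kappa$ has no zeros. Let $N\subset Y^\circ$ be the connected open set lying over its part $\zeta\ne0$.

For each point of $N$, the loop
$$\sigma\mapsto\bigl(\lambda_1\exp(ir\sigma),\,s,\,\theta,\,\zeta \exp(-i\mu\sigma)\bigr),\qquad0\le\sigma\le2\pi,$$
lies in a trajectory of $V$. Along it $\lambda_1^{-\mu}\zeta^{-r}$ is constant, and $\lambda$ winds $r$ times around $0$. By the mean value property for $1/\kappa$, the loop is traversed in complex time $2\pi i\mu/\Omega_0$, where
$$\Omega_0=\lambda_1^{-\mu}\zeta^{-r}\,b_{r+1}(s,\theta). \tag{5.2}$$

**Step 4: $\Omega_0$ extends to a regular first integral.** Consider the closed analytic set
$$\Gamma=\Bigl\{(q,T)\in Y\times\mathbb C:\ \Phi_T(q)=q,\ \int_0^T\psi(\Phi_\sigma q)\,d\sigma=2\pi ir\Bigr\}.$$
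We have $T\ne0$ on $\Gamma$.

The projection $\Gamma\to Y$ is injective. If $V(q)=0$, the second equation reads $T\psi(q)=2\pi ir$ and determines $T$. If $V(q)\ne0$, the group of periods of $q$ is trivial or infinite cyclic, since $Y$ contains no compact curve. The integral is additive on this group, so it takes a given nonzero value at most once.

Let $\Gamma_0$ be an irreducible component of $\Gamma$ containing the graph of $2\pi i\mu/\Omega_0$ over $N$. It has the same dimension as $Y$. An injective holomorphic map from a reduced pure-dimensional space to a manifold of the same dimension is an open embedding [GR, Ch. 8]. So $\Gamma_0$ is the graph of a holomorphic function $T$ on an open set $U\subset Y$. Since $\Gamma_0$ is closed, $T\to\infty$ at every boundary point of $U$.

Define $\Omega=2\pi i\mu/T$ on $U$ and $\Omega=0$ elsewhere. This function is continuous, and holomorphic off its zero set. By Radó's theorem it is holomorphic on $Y$. By (5.2) and the identity theorem, $V(\Omega)=0$ and $\Omega$ is homogeneous of weight $-\mu$.

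On $Y^\circ$ expand $\Omega=\lambda^{-\mu}\sum_{j\ge0}c_j(s,y)t^j$. Letting $t\to\infty$ in (5.2) shows that $c_j=0$ for $j>r$ and that $c_r=b_{r+1}$. For $j<r$, take the coefficient of $t^{r+j}$ in the equation $V(\Omega)=0$. By (5.1), it expresses
$$(jb_{r+1}-\mu\varphi_r)\,c_j=(j-r)\,b_{r+1}\,c_j$$
in terms of the $c_i$ and $\partial_yc_i$ with $i>j$, with regular coefficients. By descending induction all $c_j$ are rational. Being rational and holomorphic on the smooth variety $Y$, the function $\Omega$ lies in $S$.

**Step 5: the contradiction.** Take $s^0$ very general. Put $P(y,t)=\tilde\Omega(s^0;y,t)$ and $U_0=\{P\ne0\}\subset\mathbb C^2$.

The field $V/\Omega$ is complete on $\{\Omega\ne0\}$, and its flow at time $2\pi i\mu$ is the identity. On the fibre $s=s^0$ of $Y^\circ$ it projects to $(a\partial_y+b\partial_t)/P$. This gives a circle action on $U_0$.

During one full turn of the circle, $\lambda$ winds $r$ times around $0$ and $\Omega$ is constant. So $P=\lambda^\mu\Omega$ winds $\mu r$ times. Hence every stabilizer is finite, of order dividing $\mu r$. Thus $\mathbb Z/\ell$ acts freely on $U_0$ for all large primes $\ell$.

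If $\mathbb Z/\ell$ acts freely on a manifold with finitely generated homology, then $\ell$ divides the Euler characteristic [Br, III.7.10]. So $\chi(U_0)=0$, and therefore $\chi(\{P=0\})=1$. Lemma 3.2 leaves two cases.

If $P$ is simple, then so is $\Omega$, and $\operatorname{wt}\Omega\ge0$ by Lemma 4.1(2).

Otherwise $\Omega$, as a polynomial in $\tau$ over $\operatorname{Frac}R$, has only one root in an algebraic closure. Its irreducible factors over $\operatorname{Frac}R$ are then linear. Each prime factor of $\Omega$ in $S$ is homogeneous, and becomes a unit or stays irreducible in the localization $(\operatorname{Frac}R)[\tau]$. So it has degree at most 1. By Lemma 4.1(1), again $\operatorname{wt}\Omega\ge0$.

Both cases contradict $\operatorname{wt}\Omega=-\mu$. ∎

## 6. Proof of Theorem A

Define
$$X=\{z^2-h(x)^2=w\}\subset Y\times\mathbb C .$$
This affine variety is the pullback of the bundle $Y\to\mathbb C^{k+1}\setminus W$ under the finite map $(x,z)\mapsto(x,z^2-h^2)$. So it is a principal $\mathbb G_a$-bundle over $\mathbb C^{k+1}\setminus W'$, where $W'$ has codimension 2. In particular $X$ is smooth and irreducible of dimension $k+2=n$. It carries the volume form
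$$\omega=dx_1\wedge\dots\wedge dx_k\wedge dz\wedge d\vartheta,$$
where $\vartheta$ is any local fibre coordinate with $\partial\vartheta=1$.

**Flexibility.** We use the projection argument of Gromov and Winkelmann. Let $q\in\mathbb C^{k+1}\setminus W'$. For a general direction $v$, the projective line through $q$ in direction $v$ misses the projective closure of $W'$. Projecting along $v$, we find a polynomial $H$ with
$$\partial_vH=0,\qquad H|_{W'}=0,\qquad H(q)\ne0.$$

The bundle is trivial over the affine set $\{H\ne0\}$. So $\partial_v$ lifts to an LND of $\mathbb C[X][1/H]$. After multiplication by a high power of $H$, it becomes an LND of $\mathbb C[X]$. These LNDs, together with $\partial$, span the tangent spaces at all points over $q$.

**The subalgebra.** Put
$$\mathcal S=S[z,\varepsilon]/(z^2-h^2-\varepsilon w),\qquad\operatorname{wt}z=d,\quad\operatorname{wt}\varepsilon=-1 .$$
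This ring is graded because $e=2d+1$. It is free over $S[\varepsilon]$, so $\varepsilon$ is not a zero divisor.

Setting $\varepsilon=1$ identifies the weight zero part of $\mathcal S[1/\varepsilon]$ with $\mathbb C[X]$. Under this identification $\mathcal S[1/\varepsilon]=\mathbb C[X][\varepsilon^{\pm1}]$, so $\mathcal S$ is a domain. Let $B_+\subset\mathbb C[X]$ be the weight zero part of $\mathcal S$.

**Every complete field preserves $B_+$.** Let $V$ be a complete field on $X$. Extend it to $\mathcal S[1/\varepsilon]$ by $V(\varepsilon)=0$. The extension has weight zero, so it suffices to show that $V(\mathcal S)\subset\mathcal S$.

Suppose not, and let $\mu\ge1$ be least with $\varepsilon^\mu V(\mathcal S)\subset\mathcal S$. The field $\varepsilon^\mu V$ is complete on $\{\varepsilon\ne0\}\cong X\times\mathbb C^*$. By Lemma 3.1 it is complete on $\operatorname{Spec}\mathcal S$. By minimality of $\mu$, it induces a nonzero derivation $V_0$, of weight $-\mu$, of the reduced ring
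$$\mathcal S/\varepsilon\mathcal S=S[z]/\bigl((z-h)(z+h)\bigr).$$

Applying $V_0$ to the relation $(z-h)(z+h)=0$ shows that it preserves both minimal primes $(z\mp h)$. So it restricts to complete fields on the two irreducible components, each of which is a copy of $Y$. At least one of the restrictions is nonzero. Both preserve $hS$, the ideal of the intersection of the components. This contradicts Proposition 5.1.

**Some exact field does not preserve $B_+$.** The function $z|_X$ corresponds to $\varepsilon^dz$, so it lies in $B_+$. Let $0\ne f\in S$ have weight $-j<0$. Then $f|_X$ corresponds to $\varepsilon^{-j}f$. This is not in $\mathcal S$, because $S$ embeds in $\mathcal S/\varepsilon\mathcal S$. So $f|_X\notin B_+$.

Choose $0\ne u\in S$ homogeneous of negative weight. Then $u\notin R$, so $\partial u\ne0$. For $m\ge1$ define a field $V_m$ on $X$ by
$$\iota_{V_m}\omega=d(u^m\,dx_1\wedge\dots\wedge dx_k).$$
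It preserves $\omega$. Computing in the coordinates $(x,z,\vartheta)$ gives $V_m(z)=\pm\partial(u^m)$. This is a nonzero element of $S$ of weight $8e+m\operatorname{wt}u$, which is negative for large $m$. For such $m$, the field $V_m$ does not preserve $B_+$.

The fields preserving $B_+$ form a Lie algebra that contains every complete field. So $V_m$ is not a Lie combination of complete fields, whether or not those are required to preserve $\omega$. Thus $X$ has neither the ADP nor the AVDP. ∎

## References

[ADFHK] R. B. Andrist, J. Draisma, G. Freudenburg, G. Huang, F. Kutzschebauch, *A criterion for the algebraic density property of smooth affine $\mathrm{SL}_2$-varieties*, arXiv:2502.13903.

[AFHKS] R. B. Andrist, G. Freudenburg, G. Huang, F. Kutzschebauch, J. Schott, *A criterion for the density property of Stein manifolds*, Michigan Math. J. (2025), arXiv:2308.07015.

[AFKKZ] I. Arzhantsev, H. Flenner, S. Kaliman, F. Kutzschebauch, M. Zaidenberg, *Flexible varieties and automorphism groups*, Duke Math. J. 162 (2013), 767–823.

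[AK] R. B. Andrist, F. Kutzschebauch, *Algebraic overshear density property*, Beitr. Algebra Geom. (2024), arXiv:1906.04131.

[An] R. B. Andrist, *The density property for Gizatullin surfaces with reduced degenerate fibre*, J. Geom. Anal. 28 (2018).

[Br] G. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

[CEET] X. Chen, A. Eshmatov, F. Eshmatov, A. Tikaradze, *On transitive action on quiver varieties*, IMRN 2022, 7694–7728.

[DF] A. Dubouloz, D. Finston, *On exotic affine 3-spheres*, J. Algebraic Geom. 23 (2014).

[Do1] F. Donzelli, *Algebraic density property of Danilov–Gizatullin surfaces*, Math. Z. 272 (2012).

[Do2] F. Donzelli, *Makar-Limanov invariant, Derksen invariant, flexible points*, arXiv:1107.3340.

[EG] P. Etingof, V. Ginzburg, *Symplectic reflection algebras, Calogero–Moser space, and deformed Harish-Chandra homomorphism*, Invent. Math. 147 (2002), 243–348.

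[GR] H. Grauert, R. Remmert, *Coherent Analytic Sheaves*, Springer, 1984.

[HKR] G. Huang, F. Kutzschebauch, F. Rong, *Non-Runge Fatou–Bieberbach domains in Stein manifolds with the density property and non-tame families of Stein structures*, arXiv:2603.04903.

[KK1] S. Kaliman, F. Kutzschebauch, *Criteria for the density property of complex manifolds*, Invent. Math. 172 (2008), 71–87.

[KK2] S. Kaliman, F. Kutzschebauch, *Density property for hypersurfaces $UV=P(\bar X)$*, Math. Z. 258 (2008).

[KK3] S. Kaliman, F. Kutzschebauch, *Algebraic (volume) density property for affine homogeneous spaces*, Math. Ann. 367 (2017), 1311–1332.

[KL] F. Kutzschebauch, M. Leuenberger, *Lie algebra generated by locally nilpotent derivations on Danielewski surfaces*, arXiv:1311.1075.

[Ku] F. Kutzschebauch, *Flexibility properties in complex analysis and affine algebraic geometry*, arXiv:1309.3070.

[LP] L. Le Bruyn, C. Procesi, *Semisimple representations of quivers*, Trans. Amer. Math. Soc. 317 (1990).

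[ML] L. Makar-Limanov, *On the hypersurface $x+x^2y+z^2+t^3=0$ in $\mathbb C^4$ or a $\mathbb C^3$-like threefold which is not $\mathbb C^3$*, Israel J. Math. 96 (1996).

[Po] V. L. Popov, *On the Makar-Limanov, Derksen invariants, and finite automorphism groups of algebraic varieties*, arXiv:1001.1311.

[Su] M. Suzuki, *Sur les opérations holomorphes du groupe additif complexe sur l'espace de deux variables complexes*, Ann. Sci. École Norm. Sup. 10 (1977).
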